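\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}

\title[Riemannian cross-ratios]{Riemannian cross-ratios, extremal length and intersection numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which geodesic currents on a closed surface, and therefore which marked length spectra, come from Riemannian metrics without conjugate points, the conformal factor being allowed to have Sobolev regularity. The extremal length of a current is always at least $\frac\pi2$ times its self-intersection number, and the current comes from such a metric exactly when equality holds for some complex structure. As applications, we obtain a min-max procedure that reconstructs a negatively curved metric from its marked length spectrum, and we describe the filling limits of these spectra.
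\end{abstract}

\maketitle

Let $S$ be a closed oriented surface of genus at least $2$, with fundamental group $\Gamma$. The \emph{marked length spectrum} of a metric $g$ on $S$ assigns to each closed curve $\gamma$ the infimum $\ell_g(\gamma)$ of the lengths in its homotopy class. For a metric without conjugate points, this function is encoded by a positive cross-ratio function in the sense of Bonahon and \v Sari\'c \cite{BS}, that is, by a \emph{geodesic current}: a $\Gamma$--invariant Radon measure on the space of geodesics of the universal cover. This \emph{Liouville current} $L_g$ satisfies $i(L_g,\gamma)=\ell_g(\gamma)$, where $i$ is the intersection number of \cite{B1}.

The injectivity of the map $g\mapsto L_g$ is known in negative curvature \cite{Otal, Croke}, in non-positive curvature \cite{CFF}, and for Anosov metrics \cite{GLP}. We are concerned with its image. Bonahon identified the currents of metrics of \emph{constant} curvature \cite[Theorem~13]{B2}. At the other extreme, every current comes from a length pseudo-metric \cite{MT2}. The currents of non-positively curved metrics lie in between. They obey constraints which prevent them from being dense \cite{JM}, but we know of no earlier criterion that recognizes Riemannian metrics of variable curvature. We give one, which consists of a single numerical equation.

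For a smooth metric $g$, the function $\ell_g$ has a continuous linear extension to currents \cite{EPS}. The \emph{extremal length} of a current $\alpha$ for a complex structure $m$ is
$$
E_m(\alpha)=\sup_g \frac{\ell_g(\alpha)^2}{\area(g)},
$$
where $g$ ranges over the smooth metrics in the conformal class $m$; compare \cite{MT1}. It depends only on the point defined by $m$ in the Teichm\"uller space $\T(S)$.

\begin{thm}
\label{thm:Ineq}
For every geodesic current $\alpha$ and every $m\in\T(S)$,
$$
E_m(\alpha)\geq \frac\pi2\, i(\alpha,\alpha).
$$
\end{thm}

An equation of this kind survives in the limit, and smooth negatively curved metrics can converge to metrics with cone points. Some singularities must therefore be admitted. Let $g_m$ be the Poincar\'e metric of $m$. A \emph{Sobolev metric} in the class $m$ is a metric $\sigma^2g_m$, where $\sigma\in W^{1,2}(S)$ is positive outside of a set of zero capacity. It induces a distance $d_\sigma$ on the universal cover, compatible with the topology (Lemma~\ref{lem:Distance}). A \emph{line} is a properly embedded oriented $C^1$ curve in the universal cover, all of whose arcs are minimizing for $d_\sigma$. We say that the metric \emph{has no conjugate points} if its Liouville measure is swept out by lines. This means that there is a $\Gamma$--invariant measure $\lambda$ on the set of lines such that
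\begin{equation}
\label{eq:Liouville}
\iint f(\dot c(s))\,ds\,d\lambda(c)=\frac14\int f\,\sigma\,dA\,d\theta
\end{equation}
for every Borel function $f\geq0$ on the unit tangent bundle of the universal cover. Here unit vectors, the arc length $ds$ and the area $dA$ all refer to $g_m$. For a smooth metric, the condition says that every geodesic of the universal cover is minimizing, which is the usual notion.

\begin{thm}
\label{thm:Main}
For a non-zero geodesic current $\alpha$ and a complex structure $m$, the following are equivalent:
\begin{enumerate}
\item $E_m(\alpha)=\frac\pi2\, i(\alpha,\alpha)$;
\item the function $\gamma\mapsto i(\alpha,\gamma)$ is the marked length spectrum of a Sobolev metric $\sigma^2g_m$ without conjugate points.
\end{enumerate}
The function $\sigma$ is then unique. More precisely, if $\rho_j^2g_m$ is any maximizing sequence for $E_m(\alpha)$, scaled to have area $\frac2\pi\, i(\alpha,\alpha)$, then $\rho_j\to\sigma$ in $L^2(S)$.
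\end{thm}

Nothing is assumed about the regularity or the support of $\alpha$. Mart\'\i nez-Granado and Thurston \cite[Theorem~A]{MT2} proved that a function on multicurves is of the form $i(\alpha,\cdot)$ if and only if it is additive and does not increase when an essential crossing is smoothed. These two axioms and the equation $\min_m E_m(\alpha)=\frac\pi2\,i(\alpha,\alpha)>0$ consequently characterize the marked length spectra of Sobolev metrics without conjugate points.

In negative curvature, the complex structure is also singled out.

\begin{thm}
\label{thm:Inverse}
If $g$ is a smooth metric of negative curvature, the function $m\mapsto E_m(L_g)$ attains its minimum on $\T(S)$ at exactly one point, which is the conformal class of $g$.
\end{thm}

Thus $g$ is reconstructed from its marked length spectrum by the problem
$$
\min_{m\in\T(S)}\ \max_{h\in m}\ \frac{\ell_h(L_g)^2}{\area(h)},
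$$
of which it is the only solution up to isotopy and scale. We can also identify the limits of negatively curved spectra. Recall that $\alpha$ is \emph{filling} if $i(\alpha,\beta)>0$ for every current $\beta\neq0$.

\begin{thm}
\label{thm:Closure}
A filling current $\alpha$ is a limit of Liouville currents of smooth negatively curved metrics if and only if there is an $m$ such that $E_m(\alpha)=\frac\pi2\,i(\alpha,\alpha)$ and such that the supremum $E_m(\alpha)$ is approached by negatively curved metrics.
\end{thm}

The proofs start from a convex duality, which represents $\alpha$ by a family of curves spread over $S$ as evenly as possible (\S\ref{sect:Real}). The crossings of these curves bound $i(\alpha,\alpha)$, and they are most frequent when the directions are uniformly distributed (\S\ref{sect:Ineq}). The main work, in \S\S\ref{sect:Reg}--\ref{sect:Crofton}, turns the density of a uniformly distributed family into a metric with the prescribed lengths.

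Several ingredients are borrowed. The duality is modelled on congested transport \cite{CJS}, and Lemma~\ref{lem:Sobolev} uses the method of regularity by duality described in \cite{San}. That isotropy maximizes the density of crossings is classical in stochastic geometry \cite{JK}. For a smooth metric, the implication (2)$\Rightarrow$(1) of Theorem~\ref{thm:Main} is essentially Katok's length-area argument \cite{Katok}. The proof of Theorem~\ref{thm:Inverse} combines Theorem~\ref{thm:Main} with Otal's averaging of angles \cite{Otal}. Theorem~\ref{thm:Ineq} may be compared with Minsky's inequality for pairs of measured foliations \cite{Minsky}, and with the comparisons between lengths and area in \cite{CD, Ivanov, CS}.

We give no criterion for the smoothness of $\sigma$. Nor do we prove that $m$ is unique outside of the setting of Theorem~\ref{thm:Inverse}; this would contain marked length spectrum rigidity for all surfaces without conjugate points.

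\section{Currents and Sobolev metrics}
\label{sect:Prelim}

Fix $m$ and identify the universal cover with the hyperbolic plane $\HH$. Unless otherwise specified, metric notions refer to $g_m$, and $\|\cdot\|$ is the norm of $L^2(S)$. We write $a\prec b$ when $a$ is bounded by a constant times $b$. Let $D\subset\HH$ be a bounded Borel fundamental domain. Let $k_\eps(x,y)\geq0$ be a smooth kernel of integral $1$ in each variable, which depends only on $\dist(x,y)$ and vanishes when $\dist(x,y)\geq\eps$.

Currents are measures on unoriented geodesics, and $i(\alpha,\beta)$ is the mass for $\alpha\times\beta$ of the set of pairs that cross at a point of $D$. Giving half of the weight to each orientation and multiplying by $dt$ turns $\alpha$ into a finite flow-invariant measure $\widehat\alpha$ on $T^1S$. For a smooth function $\rho>0$, the length of $\alpha$ for $\rho^2g_m$ is
$$
\ell_\rho(\alpha)=\lim_{n\to\infty}\frac1n\int d_\rho\bigl(v(0),v(n)\bigr)\,d\widehat\alpha(v),
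$$
where $t\mapsto v(t)$ is the geodesic of $\HH$ tangent to a lift of $v$. A current is determined by its intersection numbers with closed curves \cite{Otal}, and the convergence of these numbers is equivalent to the convergence of currents \cite[Theorem~A]{MT2}.

We need three standard properties of a function $f\in W^{1,2}(S)$; see \cite{EG, HKST}.
\begin{enumerate}
\item[(a)] The averages of $f$ over small balls converge outside of a set of zero capacity. We always use this representative, which is quasi-continuous.
\item[(b)] For a regular $C^1$ arc $p$ we have $\|f\|_{L^2(p)}\prec\|f\|_{W^{1,2}}$, locally uniformly in $p$. Hence $\int_pf\,ds$ is continuous in $p$ for the $C^1$ topology, and it is the limit of $\int_pk_\eps*f\,ds$.
\item[(c)] Outside of a family of zero modulus, a locally rectifiable curve avoids any prescribed set of zero capacity (for instance a point), and $f$ is locally absolutely continuous along it, with the expected derivative.
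\end{enumerate}
For a piecewise $C^1$ arc $p$, set $\ell_\sigma(p)=\int_p\sigma\,ds$. Let $d_\sigma(x,y)$ be the infimum of $\ell_\sigma(p)$ over the arcs from $x$ to $y$.

\begin{lem}
\label{lem:Distance}
For a Sobolev metric, $d_\sigma$ is a distance which induces the topology of $\HH$. In particular it is proper, and quasi-isometric to the hyperbolic distance.
\end{lem}

\begin{proof}
By (b), a segment of length $r\leq1$ has $\sigma$--length $\prec r^{1/2}$. For the lower bound, fix $x$. On almost every circle centered at $x$, the function $\sigma$ is continuous and positive. Let $\omega(r)>0$ be its minimum on the circle of radius $r$, and set $h(y)=\int_0^{\dist(x,y)}\min(1,\omega)\,dr$. This Lipschitz function satisfies $|\nabla h|\leq\sigma$ almost everywhere. Mollifying in a conformal chart and using (b), we get $h(y)\leq d_\sigma(x,y)$. The last assertion holds because $d_\sigma$ is a length distance and $\Gamma$ acts cocompactly.
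\end{proof}

\section{Realizations by families of curves}
\label{sect:Real}

A \emph{path} is a unit speed Lipschitz curve $c\colon\R\to\HH$, up to translation of the parameter, whose two ends converge to distinct points of $\partial\HH$. Two paths are \emph{linked} if the geodesics with the same end points cross. A \emph{realization} of $\alpha$ is a $\Gamma$--invariant measure $\lambda$ on paths which the end point map sends to $\alpha$, and whose \emph{length measure} $N_\lambda=\int c_*(ds)\,d\lambda(c)$ is locally finite. We regard $N_\lambda$ as a finite measure on $S$. The paths that meet a given compact set have finite mass. When $N_\lambda=\tau\,dA$, we call $\tau$ the \emph{density} of $\lambda$. If $\tau\in L^2$, every family of zero modulus is negligible for $\lambda$, so that (c) holds along almost every path.

\begin{lem}
\label{lem:Lower}
For every realization $\lambda$ of $\alpha$ and every smooth $\rho>0$, we have $\int\rho\,dN_\lambda\geq\ell_\rho(\alpha)$.
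\end{lem}

\begin{proof}
Consider the pairs $(c,v)$ where $v$ is tangent to the oriented geodesic with the same end points as $c$. Modulo $\Gamma$ they carry the finite measure $P=\lambda\times dt$, which is invariant when $v$ is moved by the flow. Let $\Pi_k$ be the perpendicular to the geodesic at $v(k)$, let $x_k$ be the first point of $c$ on $\Pi_k$, and let $c_k$ be the arc of $c$ from $x_k$ to $x_{k+1}$, of length $|c_k|$. A given point of $c$ belongs to $c_0$ for an interval of vectors $v$ of length $1$. Therefore $\int\rho\,dN_\lambda=\int\ell_\rho(c_0)\,dP$.

Since $\sinh\dist(x_k,\Pi_{k+1})=\sinh1\,\cosh\dist(x_k,v(k))$, we have
\begin{equation}
\label{eq:Track}
\dist(x_k,v(k))\leq|c_k|.
\end{equation}
Hence $d_\rho(v(0),v(n))\leq\sum_{k=0}^{n-1}\ell_\rho(c_k)+(|c_0|+|c_n|)\max\rho$. Integrate and divide by $n$.
\end{proof}

\begin{prop}
\label{prop:Dual}
Suppose that $0<E_m(\alpha)<\infty$. Then $\alpha$ has a realization, invariant under reversal of orientation, with a density $\tau$ such that $\|\tau\|^2=E_m(\alpha)$. Every maximizing sequence for $E_m(\alpha)$ with $\|\rho_j\|=\|\tau\|$ converges to $\tau$ in $L^2$. If another realization has a density $\tau'\in L^2$, then
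\begin{equation}
\label{eq:Min}
\int\tau\tau'\,dA\geq\int\tau^2\,dA.
\end{equation}
\end{prop}

\begin{proof}
Let $Y$ be the space, modulo $\Gamma$, of all $(v,(c_k)_{k\in\Z})$ where $c_k\colon[0,1]\to\HH$ is a continuous arc from $\Pi_k$ to $\Pi_{k+1}$ and $c_k(1)=c_{k+1}(0)$. It is Polish for the product of the uniform topologies. It carries a shift, which covers the time $1$ map of the geodesic flow. Let $\mathcal P$ be the set of shift-invariant measures on $Y$ which project to $\widehat\alpha$ and for which $|c_0|$ is integrable.

For $P\in\mathcal P$, almost surely $|c_k|=o(|k|)$. By \eqref{eq:Track}, the concatenation of the $c_k$ then converges to the end points of $v$. Lifting $P$ to the universal cover and dividing by the shift gives a realization of $\alpha$, with length measure $N_P=\int(c_0)_*(ds)\,dP$.

Let $\mathcal K$ be the convex set of finite measures on $S$ that dominate some $N_P$. It is weak* closed. Indeed, suppose that $N_j\geq N_{P_j}$ and $N_j\to N$. Parametrize all arcs at constant speed. The integrals $\int|c_k|\,dP_j$ are bounded, so that the $P_j$ are tight by \eqref{eq:Track} and the Ascoli theorem. By lower semi-continuity of length, a limit $P$ is in $\mathcal P$ and satisfies $N_P\leq N$.

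For every smooth $\rho>0$, there is a $P\in\mathcal P$ with $\int\rho\,dN_P=\ell_\rho(\alpha)$. To see this, consider the elements of $Y$ whose arcs have constant $\rho$--speed and form a minimizing geodesic of $\rho^2g_m$. By the Morse lemma they form a compact shift-invariant set, which maps onto $T^1S$ and on which $\dist(c_0(0),v(0))$ is bounded. Lift $\widehat\alpha$ to this set, average under the shift, and pass to a limit.

Write $E=E_m(\alpha)$. Suppose that $\mathcal K$ is disjoint from the weak* compact convex set $\{f\,dA;\ \|f\|^2\leq E\}$. The Hahn-Banach theorem then provides a continuous $\rho$ with $\inf_{N\in\mathcal K}\int\rho\,dN>\sqrt E\,\|\rho\|$. Necessarily $\rho\geq0$, and by increasing it slightly we can make it smooth and positive. Then $\ell_\rho(\alpha)>\sqrt E\,\|\rho\|$, a contradiction.

Some realization therefore has a density with $\|\tau\|^2\leq E$, and we can average it with its reverse. For a maximizing sequence with $\|\rho_j\|^2=E$, Lemma~\ref{lem:Lower} gives $\int\rho_j\tau\,dA\geq E-o(1)$. Hence $\|\tau\|^2=E$ and $\rho_j\to\tau$. The same lemma applied to $\tau'$ gives \eqref{eq:Min}.
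\end{proof}

\section{Counting crossings}
\label{sect:Ineq}

Let $\lambda$ be a realization with a density $\tau\in L^2$. To a point of a path, associate its tangent vector and the two end points of the path. This sends $\lambda\times ds$ to a $\Gamma$--invariant measure $n$ on $T^1\HH\times(\partial\HH)^2$, whose quotient $\mathbf T$ is a compact bundle over $S$. Disintegrate it as $n=\tau(x)\,dA(x)\,d\nu_x$, where $\nu_x$ is a probability measure on the fiber. For an element $w$ of a fiber, $\theta$ denotes the direction of its tangent vector.

\begin{lem}
\label{lem:Kernel}
For every continuous $\Gamma$--invariant function $\phi(w,w')$,
$$
\lim_{\eps\to0}\iint_{x'\in D}k_\eps(x,x')\,\phi(w,w')\,dn(w)\,dn(w')=\int_S\tau^2\iint\phi\,d\nu_x\,d\nu_x\,dA,
$$
where $x$, $x'$ are the base points of $w$, $w'$. The analogous formula holds for any $\Gamma$--invariant measure dominated by $n$.
\end{lem}

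\begin{proof}
Only pairs with nearby base points matter, so that we can view $\phi$ as a continuous function on $\mathbf T\times\mathbf T$. Both sides are bounded by $\|\tau\|^2\sup|\phi|$. By the Stone-Weierstrass theorem, it suffices to treat products $a(w)b(w')$. For these, the statement follows from the convergence $k_\eps*f\to f$ in $L^2$.
\end{proof}

Close up a path $c$ by the arc of $\partial\HH$ located to its left, and let $u_c\colon\HH-c\to\Z$ be the winding number of the resulting loop. It is equal to $1$ near the interior of that arc, and to $0$ near the interior of the opposite arc. Its distributional derivative along a vector field $Z$ is the measure $\pm(\dot c\wedge Z)\,ds$ carried by $c$. Set $u_c^\eps=k_\eps*u_c$.

Let $Z_{w'}$ be the Killing field of translation along the geodesic tangent to $w'$, and set $\phi_0(w,w')=|w\wedge Z_{w'}|$. This is $|\sin(\theta-\theta')|$ when the base points coincide. As convolution commutes with isometries,
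\begin{equation}
\label{eq:Deriv}
|du_c^\eps(w')|\leq\int k_\eps(c(s),x')\,\phi_0(\dot c(s),w')\,ds,
\end{equation}
with equality if $\dot c\wedge Z_{w'}$ has constant sign where the kernel is not zero.

\begin{proof}[Proof of Theorem~\ref{thm:Ineq}]
We can assume $0<E_m(\alpha)<\infty$. Take $\lambda$ as in Proposition~\ref{prop:Dual}. For two paths $c$, $c'$, let $V_\eps(c,c')$ be the image in $\HH$ of the measure $|d(u_c^\eps\circ c')|$. If the paths are linked, $u_c^\eps\circ c'$ is $0$ near one end and $1$ near the other, so that $V_\eps(\HH)\geq1$.

Let $\mathcal L$ be the set of linked pairs whose geodesics cross in $D$. It has mass $i(\alpha,\alpha)$, and is a fundamental domain for the action of $\Gamma$ on linked pairs. Integrating for $\lambda\times\lambda$ and unfolding,
\begin{equation}
\label{eq:Unfold}
\int V_\eps(D)=i(\alpha,\alpha)+\int_{\mathcal L}\bigl(V_\eps(\HH)-1\bigr)+\int_{\text{unlinked}}V_\eps(D),
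\end{equation}
where the last two terms are non-negative. On the other hand, \eqref{eq:Deriv} and Lemma~\ref{lem:Kernel} give
$$
\limsup_{\eps\to0}\int V_\eps(D)\leq\int_S\tau^2\iint|\sin(\theta-\theta')|\,d\nu_x\,d\nu_x\,dA.
$$
The Fourier series of $|\sin|$ shows that
\begin{equation}
\label{eq:Fourier}
\iint|\sin(\theta-\theta')|\,d\nu_x\,d\nu_x=\frac2\pi-\frac4\pi\sum_{k=1}^\infty\frac1{4k^2-1}\Bigl|\int e^{2ik\theta}\,d\nu_x\Bigr|^2.
\end{equation}
Therefore $i(\alpha,\alpha)\leq\frac2\pi\|\tau\|^2=\frac2\pi E_m(\alpha)$.
\end{proof}

For more regular families there is a bound in the other direction.

\begin{lem}
\label{lem:Crossing}
Let $\lambda$ be a realization by embedded $C^1$ paths, with a density $\tau\in L^2$. Suppose that almost every pair with a transverse intersection has no other intersection. Then the image of $\lambda\times\lambda$ under the map which sends such a pair to its data $(w,w')$ at the crossing dominates the measure $\tau^2|\sin(\theta-\theta')|\,d\nu_x\,d\nu_x\,dA$.
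\end{lem}

\begin{proof}
Fix $\eta>0$ and a continuous invariant function $\phi\geq0$ which vanishes where $\phi_0\leq\eta$. Call a point $c(s)$ \emph{$j$--straight} if the direction of $c$ varies by less than $\eta/10$ on $[s-\frac1j,s+\frac1j]$. As $j\to\infty$, the part $n_j$ of $n$ that comes from these points increases to $n$. Fix a large $j$. For a pair of paths, let $I_\eps(c,c')$ be the integral of $k_\eps\phi\phi_0\,ds\,ds'$ over their $j$--straight points.

Suppose that $\eps$ is small in terms of $\eta$ and $j$. If $(s,s')$ contributes to $I_\eps$, the two nearly straight arcs around these parameters cross transversely, within $O(\eps/\eta)$ of $(s,s')$. As the crossing is unique, all contributing parameters lie on these two arcs. There, $\dot c\wedge Z_{\dot c'}$ has constant sign. By the equality case of \eqref{eq:Deriv}, applied to the indicator function of one side of the first arc, the integral of $k_\eps\phi_0$ over the two arcs is $1$.

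Consequently $I_\eps$ is uniformly bounded, it vanishes in the absence of a transverse crossing, and its upper limit is at most the value of $\phi$ at the crossing. The pairs that cross in $D$ have finite mass. By unfolding, the integral of $I_\eps$ over these pairs is the integral in Lemma~\ref{lem:Kernel} for $n_j$ and $\phi\phi_0$. We conclude by Fatou's lemma, letting successively $\eps\to0$, $j\to\infty$ and $\eta\to0$.
\end{proof}

\begin{prop}
\label{prop:Necessary}
Let $\sigma^2g_m$ be a Sobolev metric without conjugate points, and let $\lambda$ be as in \eqref{eq:Liouville}. Then $\lambda$ realizes a current $\alpha$ such that $E_m(\alpha)=\frac\pi2\,i(\alpha,\alpha)$, and the function $\tau$ of Proposition~{\upshape\ref{prop:Dual}} is $\frac\pi2\sigma$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:Distance} and the Morse lemma, lines stay uniformly close to hyperbolic geodesics. Hence $\lambda$ realizes a current $\alpha$, with density $\frac\pi2\sigma$.

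By (a) and (c), almost every line contains only points $x$ at which the averages of $\sigma$ have a positive limit. At such a point, the rescaled functions $z\mapsto\sigma(x+rz)$ converge to a positive constant in $W^{1,2}_{\mathrm{loc}}$, because the Dirichlet integral is scale invariant. By (b), a curve with a corner at $x$ can therefore be shortened. If two of our lines met transversely at $x$ and again elsewhere, exchanging their arcs would give a minimizing curve with a corner at $x$. So Lemma~\ref{lem:Crossing} applies.

Two lines that cross exactly once are linked, or have an end point in common. The second case is negligible. Indeed, the mass that a current gives to the geodesics with a fixed end point is carried by the axis of an element $\gamma\in\Gamma$ \cite[\S8.2]{Martelli}. The lines with the same end points as this axis have finite mass. The crossing points of those pairs that cross exactly once are thus distributed according to a finite $\gamma$--invariant measure on $\HH$, which must vanish.

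Lemma~\ref{lem:Crossing} now gives $i(\alpha,\alpha)\geq\frac2\pi\|\frac\pi2\sigma\|^2$, while $\|\frac\pi2\sigma\|^2\geq E_m(\alpha)$ by Lemma~\ref{lem:Lower}. By Theorem~\ref{thm:Ineq} both are equalities, and \eqref{eq:Min} then forces $\tau=\frac\pi2\sigma$.
\end{proof}

\section{Regularity in the equality case}
\label{sect:Reg}

In this section and the next, we assume that $\alpha\neq0$ and $E_m(\alpha)=\frac\pi2\,i(\alpha,\alpha)$. Let $\lambda$ and $\tau$ be given by Proposition~\ref{prop:Dual}, and set $\sigma=\frac2\pi\tau$. By \eqref{eq:Fourier}, the Fourier coefficients of non-zero even index of the distribution of $\theta$ vanish. Those of odd index vanish by symmetry. Hence $\lambda$ satisfies \eqref{eq:Liouville}, and $\int\sigma\,dN_\lambda=i(\alpha,\alpha)$. By \eqref{eq:Min}, $\lambda$ minimizes $\int\sigma\,dN$ among the realizations with density in $L^2$. We exploit this with three kinds of deformations.

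\begin{lem}
\label{lem:Sobolev}
The function $\sigma$ is in $W^{1,2}(S)$.
\end{lem}

\begin{proof}
Push $\lambda$ by the flow $\psi_t$ of a smooth vector field on $S$. By \eqref{eq:Liouville}, the new density is $\tau_t=(a_t\tau)\circ\psi_t^{-1}$, where $a_t(x)$ is smooth in $(t,x)$ and $a_0=1$. By \eqref{eq:Min},
$$
\|\tau_t-\tau\|^2\leq\|\tau_t\|^2-\|\tau\|^2.
$$
A change of variables shows that the right-hand side is smooth in $t$. It is non-negative and vanishes at $0$, so it is $\prec t^2$. Thus $\|\tau\circ\psi_t^{-1}-\tau\|\prec|t|$ for every flow.
\end{proof}

\begin{lem}
\label{lem:Geodesic}
Along almost every path, $\sigma$ is positive, $\dot c$ is locally absolutely continuous, and the geodesic curvature is $\partial_w\sigma/\sigma$, where $w$ is the unit normal.
\end{lem}

\begin{proof}
Let $U$ be a small disk, whose closure is disjoint from its translates. For the moment we use a conformal Euclidean coordinate, and we let $\sigma$ and $s$ denote the conformal factor and the arc length for that coordinate. Choose the origins of the paths in a Borel way.

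Fix rational numbers $a<b<a'<b'$, a vector $e$, and smooth functions $f$, $f'$. Let $A$ be any Borel set of paths such that $c[a,b']\subset U$, $f(c(a))=f'(c(b'))=0$ and $f(c(b))=f'(c(a'))=1$. Define $y(s)$ to be $f(c(s))e$ on $[a,b]$, $e$ on $[b,a']$, $f'(c(s))e$ on $[a',b']$, and $0$ elsewhere. Replace each $c\in A$ by $c+ty$, and do the same equivariantly in the translates of $U$.

The pieces of the paths are moved by three fixed diffeomorphisms. The new density is therefore in $L^2$, and $\int\sigma\,dN$ is differentiable at $t=0$ by Lemma~\ref{lem:Sobolev}. Its derivative vanishes. Since $A$ is arbitrary,
$$
\int(\nabla\sigma\cdot y+\sigma\dot c\cdot\dot y)\,ds=0
$$
for almost every $c$, and for all admissible data in any fixed countable family.

Let $s_1<s_2$ be Lebesgue points of $\dot c$ and of $\sigma\dot c$, with $c[s_1,s_2]\subset U$. Shrink $[a,b]$ to $s_1$ and $[a',b']$ to $s_2$. For $f$ and $f'$ we can use a fixed smooth step function composed with rational affine functions, with gradients $\prec1/(b-a)$ and $\prec1/(b'-a')$. In the limit, $\sigma\dot c(s_2)-\sigma\dot c(s_1)=\int_{s_1}^{s_2}\nabla\sigma\,ds$. Back in the Poincar\'e metric, this means that $\sigma\dot c$ is locally absolutely continuous, with covariant derivative $\nabla\sigma$.

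It remains to prove the positivity. The variation of $\min(1,\sigma/\delta)$ along $c\cap D$, integrated over $c$, is at most
$$
\frac1\delta\int_{\sigma<\delta}|\nabla\sigma|\,\tau\,dA\prec\int_{0<\sigma<\delta}|\nabla\sigma|\,dA,
$$
which tends to $0$ with $\delta$. By Fatou's lemma, the indicator function of $\{\sigma>0\}$ is constant along almost every path. It is equal to $1$, since $N_\lambda$ gives no mass to $\{\sigma=0\}$.
\end{proof}

\begin{lem}
\label{lem:Stable}
For every smooth function $\eta$ on $S$,
$$
\int\bigl(3\eta^2|\nabla\sigma|^2+2\sigma\eta\,\nabla\sigma\cdot\nabla\eta-\sigma^2|\nabla\eta|^2\bigr)\,dA\leq2\int\sigma^2\eta^2\,dA.
$$
\end{lem}

\begin{proof}
Move each path by the distance $t\eta$ along its left normal $w$. Let $X$ be the generator of the geodesic flow, and let $\Psi_t$ send $w\in T^1S$ to its image under the flow at time $t\eta(w)$. This is a diffeomorphism for small $t$. Let $b(w)$ be the derivative of $\eta$ in the direction orthogonal to $w$. By Lemma~\ref{lem:Geodesic} and \eqref{eq:Liouville}, the new length measure is the projection of $(\Psi_t)_*(\frac14W_t\,dA\,d\theta)$, where
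$$
W_t=(a_t^2+t^2\sigma^2b^2)^{1/2},\qquad a_t=\sigma\cosh t\eta-(X\sigma)\sinh t\eta.
$$
Its density is in $L^2$. Hence $F(t)=\int_{T^1S}(\sigma\circ\Psi_t)W_t$ has a minimum at $0$.

We have $\sigma\circ\Psi_t=\sigma+t\eta X\sigma+o(t)$ in $L^2$. We claim that replacing $W_t$ by $a_t+\frac12t^2\sigma b^2$ changes $F$ by $o(t^2)$. Both vanish almost everywhere on $\{\sigma=0\}$. Split the rest into $B_t=\{0<\sigma<C|t||\nabla\sigma|\}$ and its complement, with $C$ large. On the complement, $a_t\geq\sigma/2$; the quotient $(W_t-a_t)/t^2$ is then $\prec\sigma$, and tends pointwise to $\frac12\sigma b^2$. On $B_t$ the error is $\prec|t||\nabla\sigma|$, while $\sigma\circ\Psi_t$ has norm $\prec|t|$ in $L^2(B_t)$. The contribution of $B_t$ is thus $\prec t^2\|\nabla\sigma\|_{L^2(B_t)}=o(t^2)$. This proves the claim.

Next, the function $G(t)=\int\sigma\,(\sigma\circ\Psi_t)$ has derivative
$$
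G'(t)=\int\bigl((\sigma\eta)\circ\Psi_t^{-1}\bigr)\,\mathrm{Jac}(\Psi_t^{-1})\,X\sigma.
$$
So $G''(0)$ exists and depends continuously on $\sigma\in W^{1,2}$. It is equal to $-\int X(\sigma\eta^2)X\sigma$, since this holds for smooth $\sigma$. Collecting terms, the coefficient of $t^2/2$ in $F$ is
$$
\int_{T^1S}-X(\sigma\eta^2)X\sigma-2\eta^2(X\sigma)^2+\sigma^2\eta^2+\sigma^2b^2.
$$
It is non-negative, and integration in $\theta$ gives the statement.
\end{proof}

\begin{prop}
\label{prop:Positive}
The set $\{\sigma=0\}$ has zero capacity. In other words, $\sigma^2g_m$ is a Sobolev metric.
\end{prop}

\begin{proof}
Fix $\delta>0$ and apply Lemma~\ref{lem:Stable} to $\eta_\eps=1/(\sigma_\eps+\delta)$, where $\sigma_\eps=k_\eps*\sigma$. On a ball $B$ of radius $\eps$, the Poincar\'e inequality gives
$$
\int_B|\sigma-\sigma_\eps|^2\prec\eps^2\int_{3B}|\nabla\sigma|^2,\qquad\sup_B|\nabla\sigma_\eps|^2\prec\eps^{-2}\int_{3B}|\nabla\sigma|^2.
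$$
Summing the products over a covering of bounded multiplicity, we see that $(\sigma-\sigma_\eps)\nabla\sigma_\eps\to0$ in $L^2$. Hence $\sigma\nabla\eta_\eps\to\sigma\nabla\eta$ in $L^2$ for $\eta=1/(\sigma+\delta)$, and the lemma holds for this $\eta$. With $q=\sigma/(\sigma+\delta)$, it reads
$$
\int(1-q)(3+q)\frac{|\nabla\sigma|^2}{(\sigma+\delta)^2}\,dA\leq2\int q^2\,dA.
$$
In particular $\int_{\delta<\sigma<2\delta}|\nabla\log\sigma|^2\,dA\prec1$, uniformly in $\delta$.

Let $f_k$ be equal to $1$ where $\sigma\leq2^{-2k}$, equal to $0$ where $\sigma\geq2^{-k}$, and affine in $\log\sigma$ in between. Then $\|\nabla f_k\|^2\prec1/k$, and $f_k$ converges in $L^2$ to the indicator function of $\{\sigma=0\}$. This indicator is therefore constant almost everywhere, and it is zero since $\alpha\neq0$. Thus $f_k\to0$ in $W^{1,2}$, while $f_k$ is quasi-continuous and equal to $1$ on $\{\sigma=0\}$.
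\end{proof}

\section{The Crofton formula and the proof of Theorem~\ref{thm:Main}}
\label{sect:Crofton}

By (c), a given point of $\HH$ lies on almost no path. We can therefore define
$$
d_\lambda(x,y)=\int|u_c(x)-u_c(y)|\,d\lambda(c).
$$
For a piecewise $C^1$ arc $p$, let $\Var_p(u_c)$ be the variation of $u_c$ along the points of $p$ that are not on $c$. By \eqref{eq:Deriv} and \eqref{eq:Liouville},
$$
\int\Var_p(u_c^\eps)\,d\lambda(c)\leq(1+o(1))\int_pk_\eps*\sigma\,ds.
$$
Property (b) and Fatou's lemma give
\begin{equation}
\label{eq:Crofton}
\int\Var_p(u_c)\,d\lambda(c)\leq\ell_\sigma(p),\qquad\text{and therefore}\qquad d_\lambda\leq d_\sigma.
\end{equation}

\begin{lem}
\label{lem:Lines}
Almost every path is a line, and the $\sigma$--length of any of its arcs is the mass of the lines that meet this arc. Almost every unlinked pair is disjoint. Almost every linked pair meets in a single point, where the two lines cross.
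\end{lem}

\begin{proof}
Since we are in the equality case, the last two terms of \eqref{eq:Unfold} tend to $0$. Pass to a sequence $\eps\to0$ along which the integrands converge almost everywhere, and use the $\Gamma$--invariance. For almost every unlinked pair, $u_c$ is then constant on $c'-c$. For almost every linked pair it has variation $1$ there, and so it has a single jump.

For fixed $c'$, almost every $c$ avoids the points of $c'$ with rational parameter, so that the time of the jump is well-defined. Let $\beta_{c'}$ be the distribution of this time under $\lambda$. Then
$$
\beta_{c'}[s,t]=d_\lambda(c'(s),c'(t))\leq d_\sigma(c'(s),c'(t))\leq\int_s^t\sigma\circ c'.
$$
Evaluate the measures $\beta_{c'}$ and $\sigma\,ds$ on $c'\cap D$, and integrate over $c'$. The first gives $i(\alpha,\alpha)$ by unfolding, and the second gives $\int\sigma\,dN_\lambda=i(\alpha,\alpha)$. The inequalities are therefore equalities for almost every $c'$. In particular $c'$ is minimizing, hence embedded, and $u_{c'}$ is the indicator function of its left side.

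A short arc $p$ of $c'$ is a $C^1$ graph. By (b), we can surround it by a piecewise $C^1$ Jordan curve $q$ with $\ell_\sigma(q)$ arbitrarily close to $2\ell_\sigma(p)$. If a line $c$ meets $p$, both of its sides meet $q$, so that $\Var_q(u_c)\geq2$. By \eqref{eq:Crofton}, the lines that meet $p$ have mass at most $\ell_\sigma(p)$. This extends to all arcs of $c'$ by subdivision. But $\ell_\sigma(p)$ is already the mass of the lines that separate the ends of $p$. Applying this to the arcs with rational ends, we see that almost every $c$ meets $c'$ only at the time of a jump.
\end{proof}

\begin{lem}
\label{lem:Disjoint}
Let $A$ be a set of lines of positive mass, and choose measurably a closed ray in each of them. Then these rays meet for a set of pairs of positive mass.
\end{lem}

\begin{proof}
The arcs of length $1$ of these rays, weighted by $\lambda\times ds$, define a non-zero measure on $C^1([0,1],\HH)$. By \eqref{eq:Liouville}, their tangent vector at the midpoint has an absolutely continuous distribution in $T^1\HH$. The support of the measure thus contains two arcs with the same midpoint and with independent tangent vectors there. Any two arcs close to these intersect.
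\end{proof}

\begin{prop}
\label{prop:Crofton}
For all $x$, $y\in\HH$, the distance $d_\sigma(x,y)$ is equal to the mass $d_\lambda(x,y)$ of the lines that separate $x$ from $y$.
\end{prop}

\begin{proof}
We will find a short curve in the boundary of a thin convex polygon. Let $H_c$ be the closed left side of $c$, and let $\mathcal H$ be the set of lines that have $x$ and $y$ strictly on their left. It has positive mass, since $\lambda$ is infinite and symmetric. Let $K$ be the set of points that belong to $H_c$ for almost every $c\in\mathcal H$. It is closed. By separability, $K\subset H_c$ for almost every $c\in\mathcal H$.

Let $A$ consist of those $c\in\mathcal H$ that meet $K$. On each of them, choose measurably a point $c(s_c)\in K$. If two generic lines of $A$ meet, one of them leaves the left side of the other for good at the crossing. Its chosen point cannot come after the crossing. The rays $c(-\infty,s_c-1]$ are therefore disjoint for almost every pair, and $\lambda(A)=0$ by Lemma~\ref{lem:Disjoint}. By symmetry, the lines that meet $K$ have mass at most $d_\lambda(x,y)$.

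Choose $c_1$, $c_2$, \dots\ independently, according to a probability measure equivalent to the restriction of $\lambda$ to $\mathcal H$. Almost surely, these lines satisfy the conclusions of Lemma~\ref{lem:Lines}, no three of them are concurrent, and the sets $K_n=\bigcap_{j\leq n}H_{c_j}$ decrease to $K$. Let $B$ be a closed disk whose interior contains the $d_\sigma$--ball of center $x$ and radius $2d_\lambda(x,y)+3$. Fix $\eps\in(0,1)$. By compactness of $B$, we can choose $n$ so that the lines that meet $K_n\cap B$ have mass at most $d_\lambda(x,y)+\eps$.

The points $x$ and $y$ are interior to $K_n$. Choose two more generic lines, passing respectively through interior points $x'$ and $y'$ of $K_n$ with $d_\sigma(x,x')<\eps$ and $d_\sigma(y,y')<\eps$, and each missing the other point. Intersect $K_n$ with the closed side of the first line that contains $y'$, and with the closed side of the second line that contains $x'$. We obtain a polygon $Q$, whose boundary is a $1$--manifold containing $x'$ and $y'$. The interior of $Q$ is connected, since each line in turn meets the previous polygon in an interval.

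Almost every line meets $Q$ in an interval, and meets $\partial Q$ at most twice. By Lemma~\ref{lem:Lines}, the part of $\partial Q$ in the interior of $B$ has $\sigma$--length at most $2d_\lambda(x,y)+2\eps$. The component $J$ of $\partial Q$ that contains $x'$ therefore cannot reach $\partial B$, and is a Jordan curve. The complement of $Q$ is a union of connected unbounded sets, so it lies outside of $J$. As the interior of $Q$ is connected, $J=\partial Q$. One of the two arcs of $J$ from $x'$ to $y'$ has length at most $d_\lambda(x,y)+\eps$. Thus $d_\sigma(x,y)\leq d_\lambda(x,y)+3\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Assume (1). By Proposition~\ref{prop:Positive} and Lemma~\ref{lem:Lines}, $\sigma^2g_m$ is a Sobolev metric without conjugate points. Let $\gamma\in\Gamma$ be non-trivial. In the annulus $\HH/\langle\gamma\rangle$, smoothing all crossings of a generic curve of degree $n$ according to the orientation produces at least $n$ simple curves of degree $1$. Hence $\ell_\sigma(\gamma^n)=n\ell_\sigma(\gamma)$.

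Choose $x$ with $d_\sigma(x,\gamma x)=\ell_\sigma(\gamma)$. Then $d_\sigma=d_\lambda$ is additive along the sequence $(\gamma^kx)_{k\in\Z}$. For almost every line $c$, the sequence $u_c(\gamma^kx)$ consequently changes value at most once. It does change if $c$ is linked with the axis of $\gamma$. Otherwise it can only change if $c$ shares an end point with the axis. Lines with a common end point are unlinked, so they have zero mass by Lemmas~\ref{lem:Lines} and \ref{lem:Disjoint}. The lines that separate $x$ from $\gamma x$ thus form a fundamental domain for the action of $\gamma$ on the lines linked with its axis. This proves that $\ell_\sigma(\gamma)=i(\alpha,\gamma)$.

Conversely, assume (2). Proposition~\ref{prop:Necessary} provides a current $\alpha'$ which satisfies (1), and for which the above construction returns the given $\sigma$. Hence $i(\alpha',\gamma)=\ell_\sigma(\gamma)=i(\alpha,\gamma)$ for all $\gamma$, and $\alpha'=\alpha$. The last assertion of the theorem follows from $\sigma=\frac2\pi\tau$ and Proposition~\ref{prop:Dual}.
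\end{proof}

\section{Proof of Theorem~\ref{thm:Inverse}}

By Theorems~\ref{thm:Ineq} and \ref{thm:Main}, the conformal class of $g$ is a minimum, and every minimum $m$ satisfies $E_m(L_g)=\frac\pi2\,i(L_g,L_g)$. Let $\sigma$ and $\lambda$ be associated to such an $m$. By Lemma~\ref{lem:Lines}, we can apply Lemma~\ref{lem:Crossing}. Modulo $\Gamma$, the smaller of the two measures in that lemma already has the mass $i(L_g,L_g)$ of all linked pairs. Therefore $\tau^2|\sin(\theta-\theta')|\,d\nu_x\,d\nu_x\,dA$ is exactly the distribution of linked pairs.

Pick a vector according to the normalized measure $\sigma^2\,dA\,d\theta$, and rotate it by an angle $t\in(0,\pi)$. For each of the two vectors, independently pick end points according to the conditional measure of $n$, and join them by a geodesic of $g$. For $t$ in a set $\Theta$ of full measure, these two geodesics almost surely cross, at an oriented angle $\vartheta\in(0,\pi)$. Let $F(t)$ be the expectation of $\vartheta$.

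If $t$ is chosen with the law $\frac12\sin t\,dt$, then $\vartheta$ has the same law, because this is the distribution of crossing angles for $L_g\times L_g$. Since the angle sum of a triangle of $g$ is at most $\pi$, picking three vectors at the same point shows that
\begin{equation}
\label{eq:Super}
F(t_1+t_2)\geq F(t_1)+F(t_2)\qquad\text{when }t_1,\ t_2,\ t_1+t_2\in\Theta.
\end{equation}
Taking the expectation of $\max(0,a-\vartheta)$ gives $\int_0^a(F(t)-t)\sin t\,dt\geq0$. So $F(t)\geq t$ on a subset of positive measure of every interval $(0,a)$. For $t_0\in\Theta$ and almost every $t$, iterating \eqref{eq:Super} gives $F(t_0)\geq(t_0/t-1)F(t)$. Hence $F(t_0)\geq t_0$. As $\vartheta$ and $t$ have the same mean, $F(t)=t$ almost everywhere. As they have the same second moment, $\vartheta=t$ almost surely.

Almost all of the above triangles thus have angle sum $\pi$. They are reduced to a point, since the curvature is negative. It follows that, for almost every $x$, the $g$--geodesics provided by $\nu_x$ pass through a common point $f(x)$, with uniformly distributed directions. The map $f$ is $\Gamma$--equivariant.

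Fix a generic line $c$, and let $c^g$ be the $g$--geodesic with the same end points. Almost every line with both end points strictly to the right of $c$ stays on the right of $c$, by Lemma~\ref{lem:Lines}. The length measure of these lines has positive density at almost every $x$ such that $f(x)$ is on the right of $c^g$. Almost every such $x$ is therefore on the right of $c$, and similarly on the left. Proposition~\ref{prop:Crofton} and the Crofton formula for $g$ now give $d_g(f(x),f(y))=d_\sigma(x,y)$ for $x$ and $y$ in a set of full measure.

So $f$ extends to an equivariant isometric embedding, which is onto by completeness and invariance of domain. It induces a homeomorphism of $S$ homotopic to the identity. Being Lipschitz for $d_\sigma$, it is in $W^{1,2}_{\mathrm{loc}}$. Differentiating along the lines and using \eqref{eq:Liouville}, we get $|df(w)|_g=\sigma$ for almost every unit vector $w$. Thus $f$ is weakly conformal and preserves the orientation. By Weyl's lemma it is holomorphic from $m$ to the conformal class of $g$. \qed

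\section{Proof of Theorem~\ref{thm:Closure}}

Recall that $e^{2\phi}g_m$ has negative curvature exactly when $\Delta\phi>-1$. We show that both properties in the theorem are equivalent to the following one:
\begin{enumerate}
\item[$(*)$] for some $m$, the equality $E_m(\alpha)=\frac\pi2\,i(\alpha,\alpha)$ holds and the corresponding $\sigma$ satisfies $\Delta\log(\sigma+\eps)\geq-1$ weakly, for every $\eps>0$.
\end{enumerate}
Since $\phi\mapsto\log(e^\phi+\eps)$ is convex with slope in $(0,1)$, this differential inequality holds for smooth negatively curved metrics. It passes to limits in $L^2$. By the last assertion of Theorem~\ref{thm:Main}, the second property in the theorem implies $(*)$.

Suppose now that $\alpha$ is the limit of $\alpha_n=L_{g_n}$, where $g_n=\sigma_n^2g_{m_n}$ has negative curvature. Testing the extremal length on the Poincar\'e metric, we find that
$$
i(L_{g_{m_n}},\alpha_n)^2\prec E_{m_n}(\alpha_n)=\tfrac\pi2\,i(\alpha_n,\alpha_n)
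$$
is bounded. The space of projective currents is compact and $\T(S)$ is properly embedded in the space of currents \cite{B2}. As $\alpha$ is filling, the $m_n$ thus stay in a compact set. After extraction and isotopies, $g_{m_n}$ converges smoothly to some $g_m$. For every smooth $\rho>0$, Lemma~\ref{lem:Lower} gives
$$
\ell_\rho(\alpha)\leq\frac\pi2\liminf\int\rho\,\sigma_n\,dA,\qquad\text{while}\qquad\|\sigma_n\|^2\to\frac2\pi\,i(\alpha,\alpha).
$$
Hence $E_m(\alpha)\leq\frac\pi2\,i(\alpha,\alpha)$, and equality holds by Theorem~\ref{thm:Ineq}. Letting $\rho$ run through a maximizing sequence, we get $\liminf\int\sigma\sigma_n\,dA\geq\|\sigma\|^2$. So $\sigma_n\to\sigma$ in $L^2$, and $(*)$ follows.

Finally, assume $(*)$. The sub-mean value inequality shows that $\sigma$ is bounded, and that $k_\eps*\log(\sigma+\eps)\geq\log(\sigma+\eps)-O(\eps^2)$. Convolution by $k_\eps$ commutes with $\Delta$, so that
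$$
\rho_\eps=\exp\bigl((1-\eps)\,k_\eps*\log(\sigma+\eps)\bigr)
$$
defines a smooth negatively curved metric. Together with Jensen's inequality, these bounds give
$$
(1-o(1))\,\sigma\leq\rho_\eps\leq(1+o(1))\,(k_\eps*\sigma+\eps)
$$
uniformly on $S$. By (b), $\ell_{\rho_\eps}(\gamma)$ converges to $\ell_\sigma(\gamma)=i(\alpha,\gamma)$ for every $\gamma$. The Liouville currents of these metrics therefore converge to $\alpha$. In addition, $\rho_\eps\to\sigma$ in $L^2$, and the density of weighted closed curves among currents gives $\ell_{\rho_\eps}(\alpha)\geq(1-o(1))\,i(\alpha,\alpha)$. These metrics thus also approach the supremum $E_m(\alpha)$. \qed

\end{document}
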